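\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\title{Singularity of sparse random matrices:\\ the Cohen--Lenstra law for the torsion burst}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Build a sparse integer matrix by adding random rows one at a time, where the rows are either zero-one vectors with exactly $k\ge3$ ones (the ``combinatorial'' model) or boundaries of triangles on $n$ vertices (the ``simplicial'' model of Linial and Meshulam). Experiments show a burst of torsion in the cokernel just before the first large linear dependency appears. In both models we find the limiting distribution of every Sylow subgroup of the largest torsion group in the process. At odd primes it is the Cohen--Lenstra distribution, as conjectured for the simplicial model by Kahle, Lutz, Newman and Parsons. At the prime $2$ their conjecture fails, and we find the correct law. We also show that the giant shadow is born in a single step, which is exactly the step at which the largest torsion group appears.
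\end{abstract}

\section{Introduction}

Fix $k\ge3$, and let $R_1,R_2,\dots$ be a uniformly random ordering of the zero-one vectors of length $n$ with exactly $k$ ones. The first $m$ of them are the rows of a sparse random \emph{combinatorial} matrix. Ferber, Kwan and Sauermann~\cite{FKS} showed that if the number of ones is instead between $(1+\eps)\log n$ and $n/2$, then $n$ such rows are asymptotically almost surely (a.a.s.) linearly independent. Their proof reduces the matrix modulo small integers. For constant $k$ the first dependency comes sooner. Let $\lambda>0$ be the solution of
\[
\lambda(1-e^{-\lambda})=k(1-e^{-\lambda}-\lambda e^{-\lambda}),
\]
and put
\[
\alpha=1-e^{-\lambda},\qquad c_*=\lambda/\alpha^{k-1},\qquad \kappa=c_*\alpha^{k-2}(1-\alpha).
\]
Over any fixed field, the rows become dependent after $(1+o(1))c_*n/k$ steps (see \cite{ACGM,CEGHR,PS}). On this scale all fields look alike. The difference between them is recorded by the torsion subgroup $T_m$ of
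\[
H_m=\Lambda/\langle R_1,\dots,R_m\rangle,
\]
where $\Lambda$ is the lattice generated by all possible rows (here, the integer vectors whose sum is divisible by $k$). Let $\sigma$ be the first step at which $|T_m|$ attains its maximum over the whole process.

For a prime $q$, the \emph{Cohen--Lenstra distribution} on finite abelian $q$-groups is
\[
\mu_q(G)=\frac1{|\Aut G|}\prod_{i\ge1}(1-q^{-i}).
\]
We also need a perturbation of $\mu_2$. Writing $\Sur$ for the set of surjective homomorphisms, let
\[
\mu_2^\beta(G)=\mu_2(G)\sum_{r\ge0}e^{-\beta}\frac{\beta^r}{r!}\,|\Sur(G,\FF_2^r)|.
\]

\begin{thm}\label{thm:comb}
In the combinatorial model, the Sylow $q$-subgroup of $T_\sigma$ converges in distribution to $\mu_q$ for every odd prime $q$. The Sylow $2$-subgroup converges to $\mu_2^\beta$, where
\[
\beta=\sum_{\ell=3,5,7,\dots}\frac{((k-1)\kappa)^\ell}{2\ell}.
\]
The Sylow subgroups at any finite set of primes are asymptotically independent.
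\end{thm}

Next, let $R_1,R_2,\dots$ be the boundaries of the triangles on $n$ vertices, in uniformly random order. The columns are now the edges of $K_n$, each row has $k=3$ nonzero entries, and $\Lambda$ is the lattice of $1$-cycles. Thus $H_m$ is the first integral homology group of the Linial--Meshulam random complex~\cite{LM} with $m$ triangles. We call this the \emph{simplicial} model. Aronshtam and Linial~\cite{AL} and Linial and Peled~\cite{LP} proved that real $2$-cycles, other than those generated by boundaries of tetrahedra, appear when the average number of triangles per edge passes $c_*\approx2.754$.

In experiments, a very large torsion group appears near this point and disappears a few steps later \cite{KLNP,LuP}. Kahle, Lutz, Newman and Parsons~\cite{KLNP} called this the \emph{torsion burst}. Their main conjecture \cite[Conjecture~2]{KLNP} is that, for each prime $q$, the Sylow $q$-subgroup of $T_\sigma$ converges to $\mu_q$. Our main result settles this conjecture.

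Call a triangulation of the M\"obius band a \emph{M\"obius strip} if every triangle has exactly one edge on the boundary.

\begin{thm}\label{thm:simp}
In the simplicial model, the Sylow $q$-subgroup of $T_\sigma$ converges in distribution to $\mu_q$ for every odd prime $q$. The Sylow $2$-subgroup converges to $\mu_2^\beta$, where
\[
\beta=\sum_M\frac{\kappa^{|M|}}{|\Aut M|}.
\]
Here $M$ runs over isomorphism classes of M\"obius strips, and $|M|$ is the number of triangles. The Sylow subgroups at any finite set of primes are asymptotically independent.
\end{thm}

So the conjecture is false at $q=2$, but only just. A strip has at least five triangles, and the strips with $\ell$ triangles contribute at most $(2\kappa)^\ell/(4\ell)$. Since $\kappa\approx0.284$, we have $0<\beta<0.01$.

We also identify the step $\sigma$. Let $N$ be the number of columns. Let $\tau$ be the first step at which the rows satisfy a rational relation, ignoring in the simplicial model the relations generated by tetrahedra. The \emph{shadow density} is the proportion of all possible rows that lie in the rational span of the current rows. In the simplicial model, Linial and Peled~\cite{LP} showed that its limit, as a function of $km/N$, is discontinuous at $c_*$. It turns out that the whole jump is made by one row.

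\begin{thm}\label{thm:hit}
The following hold in both models.
\begin{enumerate}
\item[(a)] A.a.s.\ $\sigma=(1+o(1))c_*N/k$, and the shadow density is $o(1)$ at step $\sigma-1$ and $\alpha^k+o(1)$ at step $\sigma$.
\item[(b)] A.a.s.\ $|T_m|$ is maximal exactly for $\sigma\le m<\tau$. Moreover, $\Pr(\tau-\sigma=j)\to\alpha^k(1-\alpha^k)^{j-1}$ for each $j\ge1$.
\item[(c)] Let $q$ be an odd prime and $G$ a finite abelian $q$-group. For each of $T_{\sigma-1}$ and $T_\tau$, the probability that the Sylow $q$-subgroup is isomorphic to $G$ tends to
\[
\frac1{|G|\,|\Aut G|}\prod_{i\ge2}(1-q^{-i}).
\]
\end{enumerate}
\end{thm}

For example, in the combinatorial model with $q\nmid 2k$, the rows become dependent over $\FF_q$ and over $\QQ$ at the same step with probability tending to $\prod_{i\ge1}(1-q^{-i})$.

The Cohen--Lenstra law is known for Haar-random $q$-adic matrices~\cite{FW}, for matrices with independent entries \cite{NW,Woo} down to density $(1+\eps)\log n/n$~\cite{JLY}, and for sandpile groups of random regular digraphs~\cite{Mes20}. Newman~\cite{New} studied a signed version of the combinatorial model, and proved that it has no torsion when $m/n\to\infty$. M\'esz\'aros~\cite{Mes24} discovered that small subcomplexes spoil the Cohen--Lenstra law at the prime $2$ for determinantal hypertrees, and our correction is of the same kind. Short cycles also give a Poisson correction to the rank of sparse random graphs~\cite{GKSS}.

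The paper is organised as follows. In Section~\ref{sec:general} we prove a process version of the general lemma of \cite{FKS}. In Section~\ref{sec:rank} we estimate the rank over an arbitrary field. In Section~\ref{sec:stop} we separate off the part of $H_m$ that has a local explanation, leaving a subgroup $\Gamma_m$. In Section~\ref{sec:main} we deduce the theorems from the key fact that a new row which lands in $\Gamma_m$ is equidistributed in every bounded quotient of $\Gamma_m$. That fact is proved in Sections~\ref{sec:dich} and~\ref{sec:rigid}.

We remark that we treat finitely many primes at a time. Theorem~\ref{thm:hit}(c) agrees at each odd prime with the laws conjectured in \cite{KLNP} for the two groups next to the largest one, but we do not prove that these groups have bounded order. We also do not consider complexes of dimension greater than two.

\textit{Notation.} Logarithms are natural, and asymptotics are as $n\to\infty$ with $k$ fixed. We write $\ZZ_q$ for the $q$-adic integers. In a choice of constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and the constants chosen before it. We often identify a row with its support.

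\section{A general lemma}\label{sec:general}

If the rows satisfy a relation with large support, then by symmetry the last row has a good chance of lying in the span of the others. This is the idea behind \cite[Lemma~2.1]{FKS}, which goes back to Rudelson and Vershynin~\cite{RV}. Applied at every step, it shows that a large relation cannot coexist with a small shadow for long.

\begin{lem}\label{lem:general}
Let $R_1,R_2,\dots$ be a uniformly random ordering of a finite family $\cH$ of vectors over a field, and let $1\le t\le M\le|\cH|$. Let $\cE_m$ be the event that $R_1,\dots,R_m$ satisfy a relation with at least $t$ nonzero coefficients, while at most a $t/(2M)$ proportion of $\cH$ lies in their span. Then $\sum_{m\le M}\Pr(\cE_m)\le2M/t$.
\end{lem}

\begin{proof}
Let $m_*$ be the first step with such a relation. If $\cE_m$ holds, then $m=m_*$ or $\cE_{m-1}$ holds. Since $\cE_m$ does not depend on the order of $R_1,\dots,R_m$,
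\[
\frac tM\Pr(\cE_m)\le\Pr\big(\cE_m\text{ and }R_m\in\operatorname{span}(R_1,\dots,R_{m-1})\big)
\le\Pr(m_*=m)+\frac t{2M}\Pr(\cE_{m-1}).
\]
Now sum over $m\le M$.
\end{proof}

\section{The rank over an arbitrary field}\label{sec:rank}

We treat the two models together. Let $V$ be the set of columns and $\cH$ the set of possible rows, and let $\Delta=k|\cH|/N$ be the number of possible rows through a column. Give each row an independent Poisson clock of rate $1/\Delta$, and let $Y(c)$ be the set of rows whose clocks have rung by \emph{time} $c$. The first rings give our random ordering, and a fixed time $c$ corresponds to step $(1+o(1))cN/k$. Two columns are \emph{adjacent} in a set of rows if they lie in a common row. Distances and components are defined accordingly.

We use the following standard facts for fixed $c$ (see \cite{ALLM,LP} for the simplicial model). The row--column incidence graph of $Y(c)$ converges locally, in probability, to the \emph{Poisson tree}, in which each column has $\operatorname{Poisson}(c)$ child rows and each row has $k-1$ child columns. The neighbourhoods of boundedly many given columns are asymptotically independent. A.a.s.\ each column lies in at most $\log n$ rows. Finally, if $\theta'\ll\theta,1/\ell$, then a.a.s.
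\begin{equation}\label{eq:nbhd}
\text{any $\theta'N$ columns have at most $\theta N$ columns within distance $\ell$ of them.}
\end{equation}

\begin{lem}\label{lem:small}
For fixed $c$ there is $\delta>0$ such that a.a.s.\ the following holds for every prime $q$ and every $Y\subseteq Y(c)$. If $Y$ satisfies no relation in $\Lambda/q\Lambda$ with at least $\delta N$ nonzero coefficients, then $\Lambda/\langle Y\rangle$ has no $q$-torsion, and all rational relations in $Y$ are generated by tetrahedra (so in the combinatorial model there are none).
\end{lem}

\begin{proof}
The rows in a nonzero relation cover each of their columns at least twice. A.a.s.\ every such set of rows has size at least $\delta N$ or contains a tetrahedron. In the simplicial model this is \cite[Theorem~4.1]{ALLM}. In the combinatorial model it holds because the expected number of sets of $s$ rows covering at most $ks/2$ columns is $(O(s/n))^{(k/2-1)s}$.

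A.a.s.\ the tetrahedra are disjoint, so we may subtract them from a relation until it avoids a face of each. Hence the dimension of the space of relations modulo $q$ is the number of tetrahedra in $Y$. The dimension of the space of rational relations lies between these two numbers, and both claims follow.
\end{proof}

The \emph{nullity} of a family of rows is the dimension of its space of relations. A \emph{pin} is an extra row with a single nonzero entry. Put
\[
\Psi(c,h,y)=h-1+e^{-h-cy^{k-1}}+cy^{k-1}-\frac{k-1}kcy^k,\qquad \Psi^*(c,h)=\max_{0\le y\le1}\Psi(c,h,y).
\]

\begin{lem}\label{lem:rank}
Fix $c>0$, $h\ge0$ and a field. Add to $Y(c)$ an independent $\operatorname{Poisson}(h)$ number of pins at each column. A.a.s.\ the nullity is $(\Psi^*(c,h)+o(1))N$.
\end{lem}

For the combinatorial model this is essentially contained in \cite{CEGHR}. The argument below, which is related to the Aizenman--Sims--Starr scheme used there, works in both models.

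\begin{proof}
For a set $S$ of rows let $V(S)$ be the set of columns they cover, and call $\max_S(|S|-|V(S)|)$ the \emph{deficiency}. It is a lower bound for the nullity, and by Hall's theorem it is the number of rows missed by a maximum matching in the incidence graph. Bordenave, Lelarge and Salez~\cite{BLS} determined the matching number of any sequence of bipartite graphs converging locally to a two-type Galton--Watson tree. For the Poisson tree with pins, their formula says that the deficiency per column tends to $\Psi^*(c,h)$. It remains to bound the expected nullity from above.

Let $p=1-e^{-c/\Delta}$ and fix a small $\theta_0>0$. For $\theta\in[\theta_0,1]$, keep each column, with its pins, with probability $\theta$. Then include each row of $\cH$ supported on the kept columns with probability $p\theta^{1-k}$. The local limit does not depend on $\theta$. Let $\nu(\theta)$ be the expected nullity.

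Let $S$ be the set of rows and pins that occur in some relation, and let $S'$ be the set of those which are not pins. Deleting a row lowers the nullity by one if it lies in $S$, and otherwise has no effect. Suppose a column $v$ lies in $d_v\ge1$ members of $S$. Their coefficients in any relation satisfy one linear equation, so deleting $v$ and all rows through it lowers the nullity by at most $d_v-1$. Columns outside $V(S)$ have no effect. The Margulis--Russo formula therefore gives
\[
\theta\nu'(\theta)\le\E\Big[\sum_{v\in V(S)}(d_v-1)-(k-1)|S'|\Big]=\E\big[|S|-|V(S)|\big]\le(\Psi^*(c,h)+o(1))\theta N.
\]
Integrate, using dominated convergence and $\nu(\theta_0)=O(\theta_0N)$, and let $\theta_0\to0$.
\end{proof}

We record some calculus. Let $\alpha(c)$ be the largest solution of $y=1-e^{-cy^{k-1}}$. We have $\lambda>k-1$, and $u/(1-e^{-u})^{k-1}$ has positive derivative for $u\ge k-1$. So $\alpha(c_*)=\alpha$, and $\alpha(c)$ is smooth near $c_*$. The positive critical points of $\Psi(c_*,0,\cdot)$ have the form $y=1-e^{-u}$ with $u=c_*y^{k-1}\le\lambda$. The value there is $u(1-e^{-u})/k-(1-e^{-u}-ue^{-u})$, which is negative for $u<\lambda$. Hence $\Psi^*(c_*,0)=0$, and the maximum is attained only at $0$ and $\alpha$. At these two points $(\partial_c\Psi,\partial_h\Psi)$ equals $(0,0)$ and $(\alpha^k/k,\alpha)$ respectively. So as $\eps,h\downarrow0$,
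\begin{align}
\Psi(c_*-\eps,0,\alpha(c_*-\eps))&=-\alpha^k\eps/k+o(\eps),\label{eq:slope}\\
\Psi^*(c_*-\eps,h)&=\max(0,\alpha h-\alpha^k\eps/k)+o(\eps+h).\label{eq:pins}
\end{align}

\section{Stopping sets}\label{sec:stop}

As in coding theory, a set $B$ of columns is a \emph{stopping set} for a set of rows if no row meets $B$ exactly once. Unions and components of stopping sets are stopping sets. The support of a solution of the equations $x\cdot R=0$, with values in any abelian group, is a stopping set.

We rely on the inequality $(k-1)c_*e^{1-c_*}<1$. It follows from $c_*>2.75$ if $k=3$, and from $c_*>\lambda>k-1/2$ if $k\ge4$. Fix a small $\eps_0>0$, and put
\[
c_0=c_*-\eps_0/2,\qquad \rho(c)=e(k-1)(c+\eps_0)e^{-(1-k\eps_0)c}.
\]
We may assume that $c_0>2.75$ and that $\rho(c)\le\rho(c_0)<1$ for $c\ge c_0$.

Call $B$ \emph{thin} if $|B|\le\eps_0n$ in the combinatorial model, or if the graph $B$ has maximum degree at most $\eps_0n$ in the simplicial model. Then, with room to spare, at least $(1-k\eps_0)\Delta|B|$ rows of $\cH$ meet $B$ exactly once.

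A connected set $S$ of rows can be built by attaching each row to a column that is already covered. Its \emph{excess} is the number of times that a vertex of the new row, outside this column, has been seen before. (In the combinatorial model the vertices are the columns.) If $S$ covers $w$ vertices, its excess is $(k-1)|S|+1-w$ in the combinatorial model and $|S|+2-w$ in the simplicial model.

A \emph{$c$-cluster} is a thin stopping set for $Y(c)$ which is connected in $Y(c+\eps_0)$. Its excess is that of the set of rows of $Y(c+\eps_0)$ meeting it.

\begin{lem}\label{lem:cluster}
There is a constant $C$ such that the following hold for all $c\ge c_0$ and $v\in V$.
\begin{enumerate}
\item[(a)] The largest size $K$ of a $c$-cluster containing $v$ (zero if there is none) satisfies $\E K^r\le\rho(c)(Cr)^{2r+1}$ for all integers $r\ge1$.
\item[(b)] For fixed $i$, the probability that $v$ lies in a $c$-cluster of excess at least $i$ is $O(c^{2i}\rho(c)n^{-i})$.
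\end{enumerate}
\end{lem}

\begin{proof}
A \emph{pattern} is a pair $(B,S)$, of columns and rows, built from $(\{v\},\emptyset)$ by three kinds of move. An \emph{ordinary move} adds a new row meeting $B$, together with one new column of that row. A \emph{row move} adds only a new row meeting $B$. A \emph{column move} adds a new column from a row of $S$. The pattern \emph{occurs} if $S\subseteq Y(c+\eps_0)$ and $B$ is a thin stopping set for $Y(c)$.

Consider the patterns with $s$ columns, $b=O(1)$ row moves, and at most $r$ row and column moves in total. Label the columns in all $s!$ ways. The ordinary moves form a rooted forest, for which there are $(s+1)^{s-1}\le e^{s+1}s!$ choices. There are at most $s(k(s+r))^r$ ways to specify which label is $v$ and where the other moves are made. Each description has at most $((k-1)\Delta)^{|S|-b}\Delta^b$ realisations, and each of these occurs with probability at most $((c+\eps_0)/\Delta)^{|S|}e^{-(1-k\eps_0)cs}$. So the expected number that occur is at most
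\begin{equation}\label{eq:pattern}
es(k(s+r))^r(c+\eps_0)^b\rho(c)^s.
\end{equation}
For bounded $r$, requiring $S$ to have excess at least $i$ multiplies this bound by $O(s^{2i}/n^i)$, since a repeated vertex has $O(s)$ choices instead of about $n$.

A pattern with columns in a cluster and rows in $Y(c+\eps_0)$ can be \emph{completed} to one that occurs. As long as some row of $Y(c)$ meets $B$ exactly once, add a second column of that row from the cluster. This is an ordinary move unless the row came from a row move.

Any $r$ columns of a cluster containing $v$ can be joined to $v$, one at a time, by shortest paths in the cluster. This uses at most $r$ column moves and no row moves. Completing the pattern, we get $\E K^r\le\sum_s es^{r+1}(k(s+r))^r\rho(c)^s$, which gives (a).

For (b), explore the rows meeting the cluster, starting from $v$ and attaching each row to a column of the cluster. The parent of a row is the first row containing that column. Take at most $2i$ rows that witness $i$ repetitions, together with all their ancestors and the columns at which they are attached. This is a pattern of excess at least $i$, with at most $2i$ row moves and at most $2i$ column moves. Complete it, and sum the improved form of \eqref{eq:pattern} over $s$.
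\end{proof}

From time $c_0$ on, let $U$ be the union of all thin stopping sets for the current rows, and let $F=V\setminus U$. The set $F$ only grows. A row of $\cH$ is \emph{frozen} if it is supported in $F$. Let $\Gamma\subseteq H$ be the image of $\Lambda\cap\ZZ^F$, and let $\bar\Gamma$ be the subgroup of elements of $H$ with a nonzero multiple in $\Gamma$. Note that $T$ is the torsion subgroup of $\bar\Gamma$. We write $\Gamma_m$ for the group at step $m$ and $\Gamma(c)$ for the group at time $c$, and similarly for the other objects.

Call a row $R\in\cH$ \emph{free} if some homomorphism $H\to\ZZ$ vanishes on $\Gamma$ and maps $R$ to $1$. A \emph{twisted cycle} is a M\"obius strip in the simplicial model, and a loose cycle of odd length at least three in the combinatorial model. Its \emph{inner} columns are those lying in two of its rows, and its other columns are \emph{outer}. Let $r_m$ be the number of twisted cycles at step $m$ with all inner columns in $U$ and all outer columns in $F$.

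\begin{lem}\label{lem:structure}
The maximum of $r_m$ from time $c_0$ on is bounded in probability. A.a.s.\ the following hold at all these times.
\begin{enumerate}
\item[(a)] Each component of $U$ has size at most $\log^3n$. In the simplicial model the graph $F$ has minimum degree at least $0.85n$.
\item[(b)] The map $H_m\to H_{m+1}$ takes $\Gamma_m$ onto $\Gamma_{m+1}$.
\item[(c)] All but $o(|\cH|)$ rows of $\cH$ are frozen or free.
\item[(d)] $\bar\Gamma_m/\Gamma_m\cong\FF_2^{r_m}$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:cluster} at the times $c_j=c_0+j\eps_0$, noting that its bounds are summable over $j\ge0$. A thin connected stopping set at any time in $[c_j,c_{j+1}]$ is a $c_j$-cluster. Taking $r=\lceil\log n\rceil$, with probability $1-n^{-\omega(1)}$ all these clusters have size at most $\log^3n$. The union of two such sets is still thin, so the same bound holds for the components of $U$.

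In the simplicial model, suppose that some vertex has at least $0.145n$ edges in $U(c_0)$. Put $r=\lceil\log^2n\rceil$. There are at least $(0.144n)^r$ sequences of $r$ of these edges in distinct components. Completing each edge by ordinary moves in $Y(c_0)$ gives $r$ disjoint patterns, whose columns form a stopping set of size $O(\log^5n)$. At a given vertex, the expected number of such structures is at most $(nw)^r$, where
\[
w=\sum_{s\ge1}\frac{s^{s-1}}{s!}(2c_0)^{s-1}e^{-(1-o(1))c_0s}.
\]
This is the least solution of $w=e^{-(1-o(1))c_0+2c_0w}$. As $e^{-0.72c_0}<0.139$, we have $w\le0.14$. By Markov's inequality, (a) fails with probability $n^{-\omega(1)}$.

For (b), start from $U_m$, and repeatedly delete a column that is the only remaining column in one of $R_1,\dots,R_{m+1}$. What is left is the largest stopping set contained in $U_m$. Its components have size at most $k\log^3n$, so it equals $U_{m+1}$. By subtracting the rows used, in reverse order, we can turn any vector supported on $F_{m+1}$ into one supported on $F_m$. This proves (b).

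Let $i_0=1$ in the combinatorial model and $i_0=2$ in the simplicial model, so that $N=\Theta(n^{i_0})$. By Lemma~\ref{lem:cluster}(b), a.a.s.\ no $c_j$-cluster has excess greater than $i_0$, and only $o(N)$ columns lie in $c_j$-clusters of positive excess. Also, the expected number of columns in $c_j$-clusters of excess at least $i_0$ is $O(1)$.

A component $B$ of $U$ of excess zero is a tree, in which every row has at least two columns. Working outwards from any $u\in B$, we find an integer vector supported on $B$, equal to $1$ at $u$, and orthogonal to all current rows. So a row of $\cH$ meeting $B$ exactly once is free, and (c) follows.

For (d), the projection $\Lambda\to\ZZ^U$ is onto. In the simplicial model this is because $F$ is connected and spanning. In the combinatorial model it is because $F\ne\emptyset$, as $Y(c_0)$ has a giant component. Hence $H/\Gamma$ is the direct sum, over the components $B$ of $U$, of the cokernels of the current matrix restricted to $B$. Its torsion subgroup is $\bar\Gamma/\Gamma$.

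We claim that if $B$ contributes torsion, then the incidence graph of the rows meeting $B$ has just one cycle, which is twisted. This is clear in the combinatorial model, since forests and matrices whose only cycle has an even number of rows are totally unimodular.

In the simplicial model we argue as in \cite{DHK}. By Camion's theorem~\cite{Cam}, a $\{0,\pm1\}$-matrix that is not totally unimodular has a nonsingular square submatrix with an even number of nonzero entries in each row and column. Here this number must always be two. So there is a closed chain of $\ell$ triangles which cannot be coherently oriented. Gluing $\ell$ abstract triangles in the same way gives a M\"obius band with $\ell$ vertices. Thus the chain has excess at least two, with equality only if it is a M\"obius strip. Since the total excess is at most two, equality holds, and every further triangle brings a new vertex. This proves the claim.

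Now suppose that $B$ contains the inner columns of a twisted cycle. Deleting a column that lies in just one row, together with that row, does not change the cokernel. In this way we remove all rows off the cycle. If an outer column lies in $B$ we can go on to remove every row, and otherwise we are left with torsion $\ZZ/2\ZZ$. This proves (d). Twisted cycles have excess $i_0$, so the bound on $r_m$ follows too.
\end{proof}

\begin{lem}\label{lem:counts}
Fix $c\ge c_0$, and let $e(F)$ be the number of frozen rows in $Y(c)$. A.a.s.\ the following hold at time $c$.
\begin{enumerate}
\item[(a)] We have $|F|=(\alpha(c)+o(1))N$, and there are $(\alpha(c)^k+o(1))|\cH|$ frozen rows. All but $o(N)$ columns of $F$ lie in $(\alpha(c)^{k-1}+o(1))\Delta$ of them.
\item[(b)] We have $|F|-e(F)=(-\Psi(c,0,\alpha(c))+o(1))N$. If $c\le c_*$, the same formula holds for $\rank\Gamma$.
\end{enumerate}
Moreover, in any deterministic time interval $c_*\pm o(1)$, the number $r_m$ is a.a.s.\ constant, and it converges in distribution to $\operatorname{Poisson}(\beta)$.
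\end{lem}

\begin{proof}
By Lemma~\ref{lem:cluster}(a), the probability that a column lies in a component of $U$ of size greater than $s$ tends to zero as $s\to\infty$, up to an $o(1)$ error. So we may compute on the Poisson tree, using finite stopping sets. The probability that the root lies in one is the least solution of $u=e^{-c(1-u)^{k-1}}$, namely $1-\alpha(c)$. Asymptotic independence and the second moment method give (a).

A row of the tree is frozen exactly when at most one of its columns lies in a finite stopping set of its own branch. Hence
\[
e(F)/N\to\frac ck\alpha(c)^k+c\,\alpha(c)^{k-1}(1-\alpha(c)),
\]
which gives the first formula in (b). The rows meeting a tree component of $U$ are independent when restricted to it, so $\rank(H/\Gamma)=|U|-|Y(c)|+e(F)+o(N)$. For $c\le c_*$, Lemma~\ref{lem:rank} gives $\rank H=N-|Y(c)|+o(N)$. Subtracting proves (b).

The components of $U$ that contribute to $r_m$ have total size bounded in probability, so for the last statement we need only consider bounded neighbourhoods of twisted cycles of bounded length. A.a.s.\ none of these changes in a time interval of length $o(1)$. Twisted cycles are strictly balanced, so their counts in $Y(c_*)$ converge to independent Poisson variables. The mean is $c_*^{|M|}/|\Aut M|$ for a strip $M$, and $((k-1)c_*)^\ell/(2\ell)$ for a loose cycle of length $\ell$. The branches at their columns converge to independent Poisson trees. A cycle of length $\ell$ is counted when each inner column, and no outer column, lies in a finite stopping set of its own branch. This has probability $((1-\alpha)\alpha^{k-2})^\ell$.
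\end{proof}

\section{The distribution of the torsion}\label{sec:main}

In the simplicial model we give every random row an independent uniform sign, which does not affect any of our groups. The theorems reduce to the following lemma.

\begin{lem}\label{lem:equi}
For every positive integer $Q$ and every $\eta>0$ there is $\eps>0$ such that a.a.s.\ the following holds at all times in $[c_*-\eps,c_*+\eps]$. If $R$ is a uniformly random frozen row, then $|\E\chi(R)|\le\eta$ for every nontrivial character $\chi$ of $\Gamma/Q\Gamma$.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:comb}, \ref{thm:simp} and~\ref{thm:hit}]
The rank of $\Gamma$ never increases, and it falls by at most one in each step. Let $\sigma_j$ be the first step after time $c_0$ at which it is at most $j$. We will analyse the process near $\sigma_0$, and at the end show that a.a.s.\ $\sigma=\sigma_0$.

\medskip\noindent\emph{The shadow.}
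By Lemma~\ref{lem:counts}(b) and \eqref{eq:slope}, the rank of $\Gamma$ is $\Omega(N)$ at each fixed time in $[c_0,c_*)$, and $o(N)$ at time $c_*$. While it is positive, $\Gamma$ maps onto $\ZZ$. Reducing modulo $Q$, Lemma~\ref{lem:equi} shows that at most a $1/Q+\eta$ proportion of the frozen rows have finite order. So the rank falls with probability bounded away from zero in each step, and for each fixed $j$ the step $\sigma_j$ a.a.s.\ occurs at time $c_*+o(1)$.

A row is in the rational span exactly when it has finite order in $H$. Free rows have infinite order, and $Q$ and $\eta$ are arbitrary, so the shadow density at step $\sigma_0-1$ is $o(1)$. At step $\sigma_0$ every frozen row has finite order, so it is $\alpha^k+o(1)$.

\medskip\noindent\emph{Before the burst.}
Fix a nonempty finite set $P$ of primes and a large even integer $J$. Write $o_J(1)$ for a quantity that tends to zero when $n\to\infty$ and then $J\to\infty$. With probability $1-o_J(1)$ we have $r_m\le J/4$ throughout.

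Let $q\in P$ and $\sigma_J\le m\le\sigma_{J/2}$. The image of $\Gamma_m$ in $H_m/qH_m$ has dimension at least
\[
\rank H_m-\rank(H_m/\Gamma_m)-r_m\ge J/4.
\]
Free rows are nonzero in $H_m/qH_m$. So by Lemma~\ref{lem:equi}, the span of the first $m$ rows in $\Lambda/q\Lambda$ contains at most a $q^{-J/4}+o(1)$ proportion of $\cH$.

Take $\delta$ from Lemma~\ref{lem:small} with $c=2c_*$, and apply Lemma~\ref{lem:general} in $\Lambda/q\Lambda$ with $t=\delta N$ and $M=\lceil c_*N\rceil$. If $J$ is large and there is a relation with at least $\delta N$ nonzero coefficients at step $\sigma_J$, then $\cE_m$ holds for at least $J/2$ values of $m$. This has probability $O(1/J)$. So with probability $1-o_J(1)$, the group $H_{\sigma_J}$ has no $q$-torsion for any $q\in P$, and $\sigma_J<\tau$.

Condition on such a history up to $\sigma_J$, and put $r=r_{\sigma_J}$. For $q\in P$ we may identify $\bar\Gamma_{\sigma_J}\otimes\ZZ_q$ with $\ZZ_q^J$. Its submodule $A_q=\Gamma_{\sigma_J}\otimes\ZZ_q$ is everything if $q$ is odd, and has quotient $\FF_2^r$ if $q=2$.

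\medskip\noindent\emph{The burst.}
Up to $o(1)$ in total variation, any bounded number of further rows are independent and uniform in $\cH$. They add only $O(\log^3n)$ columns to $F$. So each of them is already frozen at step $\sigma_J$ with probability $\alpha^k+o(1)$, and otherwise is a.a.s.\ free when it is added.

A free row $R$ splits $H$ as $H'\oplus\ZZ R$ with $\bar\Gamma\subseteq H'$. By Lemma~\ref{lem:structure}(b), adding it leaves $\Gamma$ and $\bar\Gamma$ unchanged. Adding a frozen row replaces these two groups by their quotients by that row.

By Lemma~\ref{lem:equi}, the images of the next $J+1$ frozen rows in $\prod_{q\in P}A_q$ converge in distribution to independent Haar-random elements. A Haar-random matrix almost surely has full rank, and the Smith normal form is locally constant on matrices of full rank. So a.a.s.\ the $J$th of these rows is added at step $\sigma_0$. The next one is the first to lie in the rational span of its predecessors. Only $O(N\log^2n)=o(|\cH|)$ triangles would complete a tetrahedron, so a.a.s.\ it is added at step $\tau$. In particular, $\tau-\sigma_0$ is asymptotically geometric, and $T_m\cong T_{\sigma_0}$ for $\sigma_0\le m<\tau$.

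We now follow the computation of Friedman and Washington~\cite{FW}. Write $\ZZ_q^J/A_q\cong\FF_q^a$, so that $a=r$ if $q=2$ and $a=0$ otherwise. The group $\operatorname{GL}_J(\ZZ_q)$ is transitive on submodules with quotient $\FF_q^a$. By double counting, the number of submodules $L\subseteq A_q$ with $\ZZ_q^J/L\cong G$ is
\[
\frac{|\Sur(\ZZ_q^J,G)|}{|\Aut G|}\cdot\frac{|\Sur(G,\FF_q^a)|}{|\Sur(\ZZ_q^J,\FF_q^a)|}.
\]
Each of them is generated by $J$ Haar-random elements of $A_q$ with probability $(q^a/|G|)^J\prod_{i=1}^J(1-q^{-i})$. As $J\to\infty$, the product of these two expressions tends to $\mu_q(G)|\Sur(G,\FF_q^a)|$. Given $r$, different primes behave independently, and $r$ is asymptotically $\operatorname{Poisson}(\beta)$. This gives the laws in Theorems~\ref{thm:comb} and~\ref{thm:simp} for $T_{\sigma_0}$.

For odd $q$ and $J+1$ elements, the probability of generating $L$ is instead $|G|^{-J-1}\prod_{i=2}^{J+1}(1-q^{-i})$. This gives the law of Theorem~\ref{thm:hit}(c) for $T_\tau$. Transposing a matrix does not change the torsion of its cokernel, so the same law holds for $T_{\sigma_0-1}$.

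\medskip\noindent\emph{The maximum.}
Let $P$ increase through the odd primes. In the limit laws just found, $q$ divides $|T_{\sigma_0}|$ with probability at least $1/q$, independently for different $q$. It divides $|T_{\sigma_0-1}||T_\tau|$ with probability $O(q^{-2})$. So the number of odd primes that divide $|T_{\sigma_0}|$ but not $|T_{\sigma_0-1}||T_\tau|$ tends to infinity in probability.

Each step before $\tau$ either raises the rank of the matrix or completes a tetrahedron. In both cases $T_{m-1}$ embeds in $T_m$. Hence a.a.s.\ $|T_m|<|T_{\sigma_0}|$ for all $m<\sigma_0$.

For $m\ge\tau$, the group $\Gamma_m$ is a quotient of $\Gamma_\tau$, which is a quotient of the finite group $\Gamma_{\sigma_0}$. We have just seen that $|\Gamma_{\sigma_0}|/|\Gamma_\tau|\to\infty$ in probability, whereas $\max_mr_m$ is bounded in probability. So a.a.s., for all $m\ge\tau$,
\[
|T_m|=2^{r_m}|\Gamma_m|<|\Gamma_{\sigma_0}|\le|T_{\sigma_0}|.
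\]
Thus $\sigma=\sigma_0$, and all three theorems follow.
\end{proof}

In turn, Lemma~\ref{lem:equi} follows from the next two lemmas.

\begin{lem}\label{lem:dich}
Fix $Q$ and $\eta>0$, and let $\eps>0$ be sufficiently small. A.a.s.\ for every character $\chi$ of $\Gamma(c_*-\eps^2)$ of order dividing $Q$, the average of $\chi$ over the rows frozen at time $c_*-\eps$ is within $\eta$ of $0$ or $1$.
\end{lem}

\begin{lem}\label{lem:rigid}
There is $\eta_0>0$ such that a.a.s.\ every nontrivial character $\chi$ of $\Gamma(c_0)$ has $\chi(R)\ne1$ for at least $\eta_0|\cH|$ of the rows frozen at time $c_0$.
\end{lem}

Indeed, by Lemma~\ref{lem:structure}(b) a nontrivial character of $\Gamma$ pulls back to a nontrivial character at every earlier time. If its order divides $Q$ and its average is within $\eta$ of $1$, then it equals $1$ on all but an $O(Q^2\eta)$ proportion of the frozen rows. For small $\eta$ this is excluded by Lemma~\ref{lem:rigid}. Finally, only $O(\eps)|\cH|$ rows become frozen between times $c_*-\eps$ and $c_*+\eps$, by Lemma~\ref{lem:counts}(a). So Lemma~\ref{lem:equi} holds with $\eps^2$ in place of $\eps$ and $\eta+O(\eps)$ in place of $\eta$.

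\section{A dichotomy for characters}\label{sec:dich}

In this section we prove Lemma~\ref{lem:dich}. We first show that a solution of our linear system is almost determined by its values at one column from each of the last few rows. A first moment argument then shows that, for every solution, the other $k-1$ columns of these rows look like a random sample. This gives a fixed point equation whose only solutions are the two we want. The comparison of rows with sparser rows is in the spirit of Kahn, Koml\'os and Szemer\'edi~\cite{KKS}.

Let $G=\frac1{kQ}\ZZ/\ZZ$, choose $\eps\ll\zeta\ll\eta,1/Q$, and put $c=c_*-\eps$. Condition on a typical outcome of $Y(c)$, and write $F=F(c)$. Let $X$ be the group of all $x\in G^F$ with $x\cdot R=0$ for every frozen row $R$ of $Y(c)$.

We write a uniformly random frozen row as a tuple $R=(v_1,\dots,v_k)$. In the combinatorial model this is a random ordering of its columns. In the simplicial model it is the triple of oriented edges $(ab,bd,da)$, for a random ordering $a,b,d$ of its vertices, and we put $x_{ba}=-x_{ab}$. In both cases $x\cdot R=\sum_jx_{v_j}$, and the law of the tuple is invariant under cyclic shifts. Functions on columns will mean functions on oriented edges in the simplicial model.

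Between times $c$ and $c_*-\eps^2$, the clocks of the frozen rows ring
\[
t=\big((\eps-\eps^2)\alpha(c)^k/k+o(1)\big)N
\]
times. Condition on $t$. The rings give independent uniformly random frozen rows $R^1,\dots,R^t$. Say that $x\in X$ \emph{survives} if $x\cdot R^i=0$ for all $i$.

The quotient $\ZZ^F/(\Lambda\cap\ZZ^F)$ is free or of order $k$. So every character in Lemma~\ref{lem:dich} has the form $\chi(R)=e^{2\pi i\,x\cdot R}$ for some surviving $x$.

\begin{lem}\label{lem:pins}
Let $u_i$ be the first column of $R^i$. A.a.s.\ the homomorphism $X\to G^t$ given by $x\mapsto(x_{u_1},\dots,x_{u_t})$ has kernel of size at most $|G|^{\zeta t}$.
\end{lem}

\begin{proof}
Fix a prime $q$ dividing $|G|$. Over $\FF_q$, consider the frozen rows of $Y(c)$ together with pins at $u_1,\dots,u_t$. By Lemma~\ref{lem:counts}(a), the law of $u_i$ is within $o(1)$ of uniform. So up to $o(N)$ changes, these pins can be coupled with the pins in $F$ from Lemma~\ref{lem:rank}, where $h=(\eps-\eps^2)\alpha(c)^{k-1}/k$. By \eqref{eq:pins}, the nullity is at most $\zeta t/2$. By Lemma~\ref{lem:counts}(b) and \eqref{eq:slope}, we also have $|F|-e(F)-t\le\zeta t/2$. So the space of solutions in $\FF_q^F$ has dimension at most $\zeta t$. Now use a composition series of $G$.
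\end{proof}

Let $\cD$ be the set of \emph{dual functions}, meaning functions of the form
\[
v\mapsto\E\big[h_2(v_2)\cdots h_k(v_k)\,\big|\,v_1=v\big],
\]
where $h_2,\dots,h_k$ are complex-valued and bounded by $1$.

\begin{lem}\label{lem:net}
For fixed $\xi>0$, the set $\cD$ has a $\xi$-net of size $e^{o(N)}$ in the supremum norm.
\end{lem}

\begin{proof}
In the combinatorial model every dual function is within $O(1/n)$ of a constant. In the simplicial model, extend $h_2$ and $h_3$ by zero outside $F$. The value at $ab$ is $\sum_dh_2(bd)h_3(da)$, divided by the number of common neighbours of $a$ and $b$ in $F$. This number is at least $0.7n$ and does not depend on the $h_j$. By Hoeffding's inequality, some sample of $O(\log n)$ vertices $d$ estimates all the sums to within $\xi n/10$. Recording the sample, and the rounded values of $h_2$ and $h_3$ on the edges meeting it, gives a net of size $e^{O(n\log n)}$.
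\end{proof}

For $x\in X$, define
\[
\phi(v)=e^{2\pi ix_v},\qquad f(v)=\E\big[\,\overline{\phi(v_2)\cdots\phi(v_k)}\,\big|\,v_1=v\big].
\]
Thus $f(v)$ is the average of the values that the frozen rows through $v$ would force upon $\phi(v)$. Implicit constants in the rest of this section may depend on $Q$.

\begin{lem}\label{lem:fixed}
A.a.s.\ $\E[g(v_1)(\phi(v_1)-f(v_1))]=O(\sqrt\zeta)$ for every surviving $x$ and every $g\in\cD$.
\end{lem}

\begin{proof}
It suffices to consider $g$ in a $\zeta$-net of size $e^{o(N)}$. Let $\Phi_x(R)$ be either of the functions
\[
g(v_1)\overline{\phi(v_2)\cdots\phi(v_k)}\qquad\text{or}\qquad g(v_k)\phi(v_k).
\]
We claim that a.a.s., for all $g$ in the net and all surviving $x$,
\begin{equation}\label{eq:sample}
\frac1t\sum_{i=1}^t\Phi_x(R^i)=\E\Phi_x(R)+O(\sqrt\zeta).
\end{equation}

Put $\theta=\sqrt\zeta$. For $a\in G$, let
\[
M_x(v,a)=\E\big[\mathbf 1\{a+x_{v_2}+\dots+x_{v_k}=0\}\,(1+\theta\re\Phi_x(R))\,\big|\,v_1=v\big].
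\]
By Fourier inversion on $G$, this is a linear combination of boundedly many dual functions, with bounded coefficients that do not depend on $x$. So by Lemma~\ref{lem:net} we can partition $X$ into $e^{o(N)}$ classes, on each of which every $M_x(v,a)$ varies by at most $\zeta/|G|$.

Fix a class $X'$. Let $M(v,a)=\max_{x\in X'}M_x(v,a)$ and $A=\E\sum_aM(v_1,a)$. Then
\[
A\le1+\theta\re\E\Phi_x(R)+\zeta\qquad\text{for every }x\in X'.
\]
Consider
\[
W=\sum_{x\in X'\text{ surviving}}\ \prod_{i=1}^t(1+\theta\re\Phi_x(R^i)).
\]
If $u_1,\dots,u_t$ satisfy the conclusion of Lemma~\ref{lem:pins}, then
\[
\E[W\mid u_1,\dots,u_t]\le\sum_{x\in X'}\prod_{i=1}^tM(u_i,x_{u_i})\le|G|^{\zeta t}\prod_{i=1}^t\sum_{a\in G}M(u_i,a).
\]
The right-hand side has mean $|G|^{\zeta t}A^t$. So the probability that the conclusion of Lemma~\ref{lem:pins} holds and $W>(e|G|)^{\zeta t}A^t$ is at most $e^{-\zeta t}$. Since $t=\Omega(N)$, we can take a union bound over all classes and all $g$.

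Each surviving $x$ contributes one term to its $W$. Taking logarithms, and using $y-y^2\le\log(1+y)\le y$ for small $y$, we get
\[
\frac\theta t\sum_i\re\Phi_x(R^i)-\theta^2\le\theta\re\E\Phi_x(R)+\zeta(2+\log|G|).
\]
The same argument applies to $-\Phi_x$ and $\pm i\Phi_x$, and \eqref{eq:sample} follows.

Now apply \eqref{eq:sample} for the first function to the rows $R^i$, and for the second function to their cyclic shifts $(v_2,\dots,v_k,v_1)$, which have the same joint law. If $x$ survives, both left-hand sides equal $t^{-1}\sum_ig(u_i)\phi(u_i)$. The two expectations on the right are $\E[g(v_1)f(v_1)]$ and $\E[g(v_1)\phi(v_1)]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dich}]
Let $x$ survive, and let $b=\E[\phi(v_1)\cdots\phi(v_k)]$ be the average of the corresponding character. Since $\bar f\in\cD$, Lemma~\ref{lem:fixed} gives
\[
b=\E\big[\phi(v_1)\overline{f(v_1)}\big]=\E|f(v_1)|^2+O(\sqrt\zeta).
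\]
By cyclic symmetry, the same lemma lets us replace the $k$ factors $\phi$ by $f$ one at a time. So also $b=\E[f(v_1)\cdots f(v_k)]+O(\sqrt\zeta)$. Therefore
\[
\E\Big[\frac1k\sum_j|f(v_j)|^2-\prod_j|f(v_j)|\Big]\le O(\sqrt\zeta).
\]
As $k\ge3$, the function $k^{-1}\sum_ja_j^2-\prod_ja_j$ is nonnegative on $[0,1]^k$, and it vanishes only at $(0,\dots,0)$ and $(1,\dots,1)$. Take $\zeta\ll\xi\ll\eta$. With probability at least $1-\xi$, the numbers $|f(v_j)|$ are then all within $\xi$ of $0$ or all within $\xi$ of $1$.

Two independent random columns of $F$ can be joined by a path of at most four random frozen rows, each of which equals any given row with probability $O(1/|\cH|)$. This is clear in the combinatorial model. In the simplicial model, given edges $pq$ and $p'q'$, pick a random common neighbour $z$ of their endpoints in $F$, and then a random common neighbour $z'$ of $z,p,p'$. Use the triangles $pqz$, $pzz'$, $p'zz'$ and $p'q'z$, noting that $|f|$ does not depend on orientation.

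It follows that one of the two alternatives holds with probability $1-O(\xi)$. Hence $b$ is within $O(\xi)$ of $0$ or $1$.
\end{proof}

\section{Characters that are almost trivial}\label{sec:rigid}

It remains to prove Lemma~\ref{lem:rigid}. Throughout this section $Y=Y(c_0)$. A \emph{cocycle} is a vector $x\in(\RR/\ZZ)^V$ with $x\cdot R=0$ for all $R\in Y$. As $\RR/\ZZ$ is divisible, every character of $\Gamma$ is induced by a cocycle. Two operations preserve this character. We may subtract a vector that vanishes on $\Lambda$, and we may erase a component of the support of $x$ that lies in $U$.

\begin{lem}\label{lem:support}
Let $\eta_0\ll\eta_1$. A.a.s.\ every character of $\Gamma$ that equals $1$ on all but $\eta_0|\cH|$ frozen rows is induced by a cocycle with at most $\eta_1N$ nonzero entries.
\end{lem}

\begin{proof}
Take a cocycle $x$ inducing the character. We first arrange that $x$ has $O(\eta_0N)$ nonzero entries in $F$.

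In the combinatorial model, some $(k-1)$-subset of $F$ lies in only $O(\eta_0n)$ exceptional rows. So $x$ takes a single value $a$ on all but $O(\eta_0n)$ columns of $F$. Then $ka=0$, and we subtract the constant vector $a$.

In the simplicial model, pick a random vertex $z$. For each vertex $y$ pick a random common neighbour $p(y)$ of $y$ and $z$ in $F$, and put $h(y)=x_{zp(y)}+x_{p(y)y}$. For a random edge $yy'$ of $F$, the vertices of the closed walk $z,p(y),y,y',p(y')$ have at least $n/4$ common neighbours in $F$. Coning the walk from a random one gives five frozen triangles, each of which is exceptional with probability $O(\eta_0)$. So for some outcome, $x_{yy'}=h(y')-h(y)$ on all but $O(\eta_0N)$ edges of $F$. We subtract this coboundary.

Now erase the components of the support that lie in $U$. Each remaining column is within distance $s$ of the $O(\eta_0N)$ remaining columns in $F$, or lies in a component of $U$ of size greater than $s$. By Lemma~\ref{lem:cluster}(a) and local convergence, for a large constant $s$ there are a.a.s.\ at most $\eta_1N/2$ columns of the second kind. By \eqref{eq:nbhd} the same is true of the first kind.
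\end{proof}

In the combinatorial model this proves Lemma~\ref{lem:rigid}: with $\eta_1=\eps_0$ the support is a thin stopping set, so it lies in $U$ and the character is trivial. In the simplicial model a small support may have vertices of high degree. We remove them using the following form of the stability of the giant component (compare \cite{LMc}).

\begin{lem}\label{lem:link}
For every $\theta>0$ there are $\xi>0$ and $\ell$ such that the following holds. Let $K$ be a graph on $n-1$ vertices with minimum degree at least $0.84n$, and let $L$ be a binomial random graph on the same vertices with edge probability $(c_0+o(1))/n$, where $2.75<c_0<2.76$. Then with probability $1-o(1/n)$, the graph $L$ has this property.

Suppose that $W$ is a set of at most $\xi n$ edges, and the vertices are coloured so that all edges of $(L\cap K)\setminus W$ are monochromatic. Then after deleting some colour class from $L$, all but $\theta n$ of the remaining vertices lie in components that have radius at most $\ell$ and contain no endpoint of an edge of $W$.
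\end{lem}

\begin{proof}
Choose $\xi\ll1/s\ll\theta'\ll1/\ell\ll\theta$. Write $L=L_1\cup L_2$, where $L_1$ and $L_2$ are independent, with edge probabilities $2.7/n$ and at least $0.04/n$. With probability $1-o(1/n)$, the analogue of \eqref{eq:nbhd} holds in $L$, and the numbers of vertices with given local properties are within $o(n)$ of their means.

Call a vertex \emph{small} if its component in $L_1\cap K$ has fewer than $s$ vertices. An exploration of up to $s$ vertices of this component, avoiding any bounded set, dominates a $\operatorname{Poisson}(2.2)$ branching process. That process dies out with probability less than $1/4$. So at least $0.7n$ vertices are not small. Exploring from the vertices of a path in turn, we also see that the expected number of paths of length $\ell$ in $L$ consisting of small vertices is at most $0.7^\ell n$. So at most $\theta n/2$ vertices start such a path.

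Take a maximal family of disjoint connected $s$-sets in $L_1\cap K$, and attach the other vertices that are not small to them along shortest paths. This gives at most $n/s$ connected \emph{cells}, of diameter at most $3s$. The cells meeting an edge of $W$ cover at most $\theta'n$ vertices, and the others are monochromatic.

Suppose no colour covers all but $\theta'n$ vertices of these other cells. Then we can split their colours into two groups, one covering at least $\theta'n$ vertices and the other at least $0.3n$. There are at least $0.14\theta'n^2$ edges of $K$ between the two groups. By a Chernoff bound, and a union bound over the at most $3^{n/s}$ pairs of disjoint unions of cells, $L_2$ contains more than $\xi n$ of these edges. This is a contradiction.

So after deleting one colour class, at most $2\theta'n$ of the remaining vertices are not small. At most $\theta n/2$ vertices are within distance $\ell$ of these or of $W$. Any other remaining vertex that does not start a path of $\ell+1$ small vertices lies in a component of the required kind.
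\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid} in the simplicial model]
Take $\xi$ and $\ell$ from Lemma~\ref{lem:link} with $\theta=\eps_0$, and choose $\eta_0\ll\eta_1\ll\eta_2\ll1/s\ll\xi$. For a set $Z$ of vertices, let $Y-Z$ be the complex induced on the other vertices. A \emph{link edge} of a vertex $v$ is an edge that forms a triangle of $Y$ with $v$. The link edges form a random graph $L_v$, which is independent of $Y-v$.

Let $K_v$ be the set of edges of $Y-v$ that lie in no thin stopping set for $Y-v$. The proof of Lemma~\ref{lem:structure}(a) shows that $K_v$ has minimum degree at least $0.84n$ with probability $1-n^{-\omega(1)}$. So a.a.s.\ the conclusion of Lemma~\ref{lem:link} holds for $(K_v,L_v)$, for every $v$.

For $v\in Z$, call a link edge of $v$ \emph{crowded} if it is within distance $2s+1$, in $Y-v$, of another link edge of $v$ or of an edge meeting $Z$. We claim that a.a.s., whenever $|Z|\le\eta_2n$, each $v\in Z$ has at most $\xi n/2$ crowded link edges.

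To see this, condition on $Y-v$. By \eqref{eq:nbhd}, at most $\xi n^2/30$ edges are within distance $2s+1$ of an edge meeting $Z$. At most $\xi n/4$ of them lie in $L_v$, with probability $1-e^{-\Omega(\xi n)}$, which permits a union bound over $Z$ and $v$. Also, balls of radius $2s+1$ have polylogarithmic size, so the expected number of pairs of link edges within this distance is polylogarithmic. With probability $1-n^{-\omega(1)}$ there are fewer than $\sqrt n$ disjoint such pairs, and then only $o(n)$ link edges belong to one. This proves the claim.

Now suppose that a nontrivial character violates the lemma. Choose a cocycle $x$ inducing it whose support $B$ is as small as possible. Then $|B|\le\eta_1N$ by Lemma~\ref{lem:support}, and $B$ is not thin. So the set $Z$ of vertices of degree greater than $\eps_0n$ in $B$ satisfies $1\le|Z|\le\eta_2n$. The set $B'$ of edges of $B$ avoiding $Z$ is a thin stopping set for $Y-Z$.

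Call a link edge of a vertex in $Z$ \emph{deep} if it is not crowded, it lies in $B'$, and its component in $B'$ contains an edge at distance at least $s$ from it. Here distances and components are taken in $Y-Z$. Distinct deep edges are at distance greater than $2s$ from each other. We next show that there are fewer than $\xi|Z|n/2$ of them.

Suppose not. We build a set $B''\subseteq B'$, starting from the empty set. While some deep edge is at distance greater than $s$ from $B''$, add it as a new root, together with $s$ further edges along a shortest path in $B'$. Then complete $B''$ to a stopping set for $Y-Z$ by ordinary moves, as in Lemma~\ref{lem:cluster}. At the end every deep edge is within distance $s$ of $B''$. So $b=|B''|\ge\xi|Z|n/2$, and we have a forest on $B''$ with $j\le b/s$ roots, each of which forms a triangle of $Y$ with a vertex of $Z$.

There are at most $b^b/j!$ rooted forests with $j$ roots on $b$ labelled points. At least $(1-3\eps_0)\Delta b$ triangles avoid $Z$ and meet $B''$ exactly once. Write $\rho=\rho(c_0)$. Counting as in \eqref{eq:pattern}, for given $Z$ and $b$ the expected number of these structures is at most
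\[
\rho^b\sum_{j\le b/s}\frac{(2|Z|n)^j}{j!}\le\rho^b\sum_{j\le b/s}\frac{(4b/\xi)^j}{j!}\le\rho^{b/2}.
\]
The sum over all nonempty $Z$ and all $b\ge\xi|Z|n/2$ is $o(1)$. So a.a.s.\ no such structure exists, and the bound on deep edges holds.

We can therefore choose $v\in Z$ for which the set $W$ of crowded or deep link edges has size at most $\xi n$. Let $B_v$ be the set of edges of $B$ avoiding $v$. If a link edge of $v$ lies in $B\setminus W$, then its component in $B_v$ has radius less than $s$ and contains no other link edge of $v$. This component is a stopping set for $Y-v$ of polylogarithmic size, so the link edge is not in $K_v$.

Colour each vertex $u\ne v$ by $x_{vu}$. By the last paragraph and the cocycle equation, every edge of $(L_v\cap K_v)\setminus W$ is monochromatic. Subtract a coboundary supported on the edges at $v$, so that the colour given by Lemma~\ref{lem:link} becomes zero. This does not change $B_v$.

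All but $\eps_0n$ of the edges $vu$ in the new support now lie in components of the support of polylogarithmic size. Indeed, such a component consists of the edges from $v$ to a subgraph of $L_v$ of radius at most $\ell$, together with the components in $B_v$ of the link edges meeting that subgraph, and none of these link edges is in $W$. These components are thin, so we may erase them.

The resulting cocycle induces the same character. It has at most $\eps_0n$ nonzero entries at $v$, and no new nonzero entries elsewhere. This contradicts the minimality of $B$.
\end{proof}

\end{document}
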